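# The low-complexity domino problem is undecidable, with threshold of order √|D|

Claude

*Autonomous unpublished manuscript*

## Abstract

Kari asked whether a nonempty two-dimensional subshift defined by at most $|D|$ allowed patterns of a finite shape $D$ must contain a periodic configuration. This would make emptiness of such subshifts decidable. The answer is yes for convex shapes (Kari and Moutot) and for tilings by one tile (Bhattacharya). We show that in general it is no, and that emptiness is undecidable. This holds over the binary alphabet with only $C\sqrt{|D|}$ allowed patterns, where $C$ is an absolute constant. It also holds for row-convex polyominoes with $|D|^{2/3+\varepsilon}$ allowed patterns.

The square root is optimal: we prove that every non-periodic configuration has at least $2\sqrt{|D|}$ patterns of every shape $D$, and that this bound is sharp. Every configuration in our subshifts is a sum of three periodic configurations, and three cannot be replaced by two.

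## 1. Introduction

A *configuration* is a map $c:\mathbb Z^2\to\mathcal A$, where $\mathcal A\subset\mathbb Z$ is finite. A map on $\mathbb Z^2$ is *periodic* if it is invariant under some nonzero translation. A *shape* is a nonempty finite set $D\subset\mathbb Z^2$. The *$D$-patterns* of $c$ are the maps $d\mapsto c(v+d)$ on $D$, for $v\in\mathbb Z^2$. Their number is $P_c(D)$.

For $\mathcal P\subseteq\mathcal A^D$, let $X(D,\mathcal P)$ be the set of configurations whose $D$-patterns all lie in $\mathcal P$. This is a subshift of finite type (SFT). It is *aperiodic* if it is nonempty and contains no periodic configuration. It has *low complexity* if $|\mathcal P|\le|D|$. The *domino problem* asks whether $X(D,\mathcal P)$ is nonempty. Without a restriction on $|\mathcal P|$ it is undecidable [2].

Kari [9, Section 5] raised the following problem.

> Does every nonempty two-dimensional low-complexity SFT contain a periodic configuration, whatever the shape $D$? If so, the domino problem for these SFTs would be decidable.

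### Previous results

**Positive results.** Kari and Moutot [10] proved both statements when $D$ is convex. The translational tilings by one finite tile form a low-complexity SFT, and Bhattacharya [3] proved both statements for these. Greenfeld and Tao [8] extended his theorem to multi-tilings.

**Undecidability.** Kari and Moutot [10] proved that the domino problem is undecidable for rectangles with $(1+\varepsilon)|D|$ allowed patterns, and refined the excess term. Their bounds all exceed $|D|$.

**Non-convex shapes.** Sander and Tijdeman [14] and Cassaigne [4] found non-periodic configurations with $P_c(D)\le|D|$. Khetan [12] recently found one for which $D-D$ generates $\mathbb Z^2$ and the orbit closure has no periodic point. His example is a tiling by one tile, so the corresponding SFT still has periodic points.

**Higher dimensions.** Aperiodic single tiles exist, and tiling by one tile is undecidable, in high dimension [6, 7] and in dimension three [13, 5]. This answers the analogous problem in dimensions at least three. Bhattacharya's theorem rules out that route in the plane.

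### New results

A *row-convex polyomino* is an edge-connected shape each of whose rows is an interval. In particular, it has no holes.

**Theorem 1.** *There is an absolute constant $C$ such that the following holds. Fix a rational $\varepsilon\in(0,1/3]$, and consider either of these classes of pairs $(D,\mathcal P)$ with $\mathcal P\subseteq\{0,1\}^D$:*

*(a) $|\mathcal P|\le\min\{|D|,\ C\sqrt{|D|}\}$;*

*(b) $D$ is a row-convex polyomino and $|\mathcal P|\le|D|^{2/3+\varepsilon}$.*

*The class contains pairs with $|D|$ arbitrarily large for which $X(D,\mathcal P)$ is aperiodic. The domino problem on the class is $\Pi^0_1$-complete, hence undecidable. In all the SFTs constructed, every configuration is a sum of three periodic $\{0,1\}$-valued configurations.*

This answers Kari's problem in the negative. The next two theorems show that the square root and the number three are optimal.

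**Theorem 2.** *If $c$ is not periodic, then $P_c(D)\ge2\sqrt{|D|}$ for every shape $D$. For every $n\ge1$ there are a shape $D$ with $|D|=n$ and a non-periodic binary $c$ with $P_c(D)=\lceil2\sqrt n\rceil$.*

**Theorem 3.** *An SFT that contains a sum of two periodic maps $\mathbb Z^2\to\mathbb C$ contains a periodic configuration.*

A two-dimensional SFT with a periodic point has a doubly periodic point. Both emptiness and the existence of a doubly periodic point are semidecidable. By this classical argument of Wang (see [9]), Theorem 2 makes the domino problem decidable when $|\mathcal P|<2\sqrt{|D|}$. So for arbitrary shapes, **the threshold for aperiodicity and for undecidability lies between $2\sqrt{|D|}$ and $C\sqrt{|D|}$.**

### Method and credit

We follow Szabados [15] in viewing a low-complexity configuration as a sum of periodic ones and asking what a given number of summands permits. Theorem 3 is a short adaptation of his repeated-stripe argument for two summands. Theorem 2 uses his device of finding a large subshape that supports no annihilator. Here that subshape is a spanning forest.

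For Theorem 1 we use the decomposition as a construction, in three steps.

1. Three periodic summands coupled by local rules can simulate a Turing machine (Section 3).
2. The summands can be stretched by any factor $\ell$ without increasing the number of cells that the rules inspect (Section 4).
3. We place the summands on different cosets of a lattice. A window with about $\ell^2$ cells, almost all of which see the same summand, then has only $O(\ell)$ patterns (Section 5).

Step 1 borrows two ideas from the Sudoku puzzles of Greenfeld and Tao [6, 7]: forcing last nonzero $p$-adic digits, and using the valuations at two primes as coordinates. The latter has a precursor in work of Aanderaa and Lewis [1]. The Sudoku rules use many directions, and we reduce these to three by recording two digits. Placing layers on different cosets goes back to [4, 14].

Besides standard computability theory, the proofs use one outside result, and only for Theorem 2. It is stated in Section 2.2.

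Intervals $[a,b]$ and $[a,b)$ are intervals of integers, and $\mathbb N=\{0,1,2,\dots\}$.

## 2. The two optimality theorems

### 2.1 Proof of Theorem 3

Let $c=c_1+c_2\in X(D,\mathcal P)$, where $c_i$ has period $u_i\ne0$. If $u_1,u_2$ are parallel, then $c$ is periodic. Otherwise let $\psi$ be the linear form with $\psi(u_1)=0$ and $\psi(u_2)=1$, and let $b$ be the diameter of $\psi(D)$. The stripe $S=\{z\in\mathbb Z^2:0\le\psi(z)\le b\}$ equals $F+\mathbb Zu_1$ for a finite set $F$.

By the pigeonhole principle there are integers $j$ and $h>b$ such that
$$c(z+(j+h)u_2)-c(z+ju_2)=0\qquad(z\in F).$$
The summand $c_2$ cancels on the left, so the left side is $u_1$-periodic in $z$. It therefore vanishes on $S$. After translating $c$ we may assume $j=0$.

Let $c'$ be the $hu_2$-periodic configuration that agrees with $c$ on $\{0\le\psi<h\}$. Then $c'$ agrees with $c$ on $\{0\le\psi\le h+b\}$. Every translate of $D$ can be moved into this region by a multiple of $hu_2$. Hence $c'\in X(D,\mathcal P)$. ∎

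### 2.2 Proof of Theorem 2

Write $(\sigma^vc)(z)=c(z+v)$ and $\Delta_v=\sigma^v-1$. A *polynomial* is a finite sum $f=\sum_v f_v\sigma^v$ with complex coefficients.

**Theorem (Kari and Szabados [11]).** *If a configuration $c$ satisfies $fc=0$ for a nonzero polynomial $f$, then $\Delta_{v_1}\cdots\Delta_{v_m}c=0$ for some nonzero $v_1,\dots,v_m\in\mathbb Z^2$.*

Let $c$ be non-periodic. Let $I$ be the vector space of polynomials $f$ supported in $D$ for which $fc$ is constant. These are the linear functionals on $\mathbb C^D$ that are constant on the $D$-patterns of $c$. The affine span of those patterns thus has dimension $|D|-\dim I$, so
$$P_c(D)\ge|D|-\dim I+1.\tag{1}$$
If $I=0$ we are done, because $|D|+1\ge2\sqrt{|D|}$. Otherwise $\Delta_{(1,0)}f$ annihilates $c$ for some nonzero $f\in I$. Choose a relation $\Delta_{v_1}\cdots\Delta_{v_m}c=0$ with all $v_i\neq0$ and $m$ minimal. Since $c$ is not periodic, $m\ge2$.

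In any such relation of length $m$, the vectors are pairwise non-parallel. Indeed, if two of them had a common nonzero multiple $w$, their two factors could be replaced by $\Delta_w^2$. A bounded function killed by $\Delta_w^2$ is killed by $\Delta_w$, so the relation could be shortened.

**Claim.** *Let $i\in\{1,2\}$, and let $u_i$ be the primitive vector in the direction of $v_i$. There is $\omega_i\ne0$ such that*
$$\sum_{n\in\mathbb Z}f_{z+nu_i}\,\omega_i^{\,n}=0\qquad(f\in I,\ z\in\mathbb Z^2).\tag{2}$$

*Proof.* The function $g=\big(\prod_{j\ne i}\Delta_{v_j}\big)c$ takes finitely many values and has period $v_i$. It is not doubly periodic. Otherwise it would have a period parallel to some $v_j$ with $j\ne i$, giving a relation of length $m$ with two parallel vectors.

Choose coordinates in which $u_i=(1,0)$ and $v_i=(q,0)$, and expand
$$g(x,y)=\sum_{\omega^q=1}\omega^xs_\omega(y).$$
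Each $s_\omega$ takes finitely many values, and some $s=s_\omega$ is not periodic. The term $\omega^xs(y)$ is obtained from $g$ by applying $q^{-1}\sum_{n=0}^{q-1}\omega^{-n}\sigma^{(n,0)}$. It is therefore a polynomial applied to $c$, so every $f\in I$ sends it to a constant. Taking $x=0$ shows that
$$\sum_jF_j\,s(y+j)\ \text{ is constant in }y,\qquad\text{where }F_j=\sum_nf_{(n,j)}\omega^n.$$
If some $F_j\ne0$, this recurrence determines $s$ in both directions from any block of a fixed length. Some block repeats, so $s$ is periodic, a contradiction. Thus all $F_j$ vanish, which is (2). ∎

Form a bipartite graph whose vertices are the lines in directions $u_1$ and $u_2$ that meet $D$. Each point of $D$ is an edge joining the two lines through it. The graph has no multiple edges. Let $U\subseteq D$ consist of a spanning tree of each component.

By (2), no vertex meets the support of an element of $I$ in exactly one edge. A forest with at least one edge has a leaf. So no nonzero element of $I$ is supported in $U$, and $\dim I\le|D|-|U|$.

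A component with $a$ and $b$ vertices on its two sides has $e\le ab$ edges. It contributes $a+b-1\ge2\sqrt e-1$ edges to $U$. For $e,e'\ge1$ we have
$$(2\sqrt e-1)+(2\sqrt{e'}-1)\ge2\sqrt{e+e'}-1,$$
because $(\sqrt e+\sqrt{e'}-\tfrac12)^2-(e+e')=2\sqrt{ee'}-\sqrt e-\sqrt{e'}+\tfrac14>0$. Hence $|U|\ge2\sqrt{|D|}-1$, and (1) gives $P_c(D)\ge2\sqrt{|D|}$.

**Sharpness.** Put $c(2x,2y)=1$ for $x\ge0$, put $c(2x+1,2y+1)=1$ for $y\ge0$, and put $c=0$ elsewhere. If $c$ is invariant under $v$, it is invariant under $2v$, which forces $v=0$.

Let $s=\lceil2\sqrt n\rceil$, $a=\lfloor s/2\rfloor$ and $b=\lceil s/2\rceil$. Then $ab=\lfloor s^2/4\rfloor\ge n$. Let $D$ be any $n$-element subset of $2([0,a)\times[0,b))$. There are two constant patterns, at most $a-1$ others depending only on $x$, and at most $b-1$ others depending only on $y$. So $P_c(D)\le s$. ∎

## 3. Three sequences can compute

Let $H=\{x\in\mathbb Z^3:x_1+x_2+x_3=0\}$. A *system* $(A,T,R)$ consists of a finite alphabet $A$, a finite set $T\subset\mathbb Z$, and a set $R\subseteq A^{\{1,2,3\}\times T}$. A *solution* is a triple of sequences $a_1,a_2,a_3:\mathbb Z\to A$ such that
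$$\big(a_k(x_k+t)\big)_{k,t}\in R\qquad\text{for all }x\in H.$$

**Proposition 4.** *There are a fixed alphabet $A$ and a computable sequence of systems $S_N=(A,T_N,R_N)$, $N\ge1$, with $T_N=\{0,1,5^N,2\cdot5^N\}$, such that:*

1. *in every solution of $S_N$, none of the three sequences is periodic;*
2. *the set of $N$ for which $S_N$ has a solution is $\Pi^0_1$-complete.*

Neither $|A|$ nor $|T_N|$ depends on $N$. This is what will make $C$ absolute.

### 3.1 A rule that forces $p$-adic structure

Let $p\ge5$ be prime, let $\mathbb Z_p$ be the $p$-adic integers, and put $U_p=(\mathbb Z/p^2\mathbb Z)^\times$. For nonzero $r\in\mathbb Z_p$, let $\nu_p(r)$ be its valuation, and put
$$[r]_p=p^{-\nu_p(r)}r\bmod p^2\ \in U_p.$$
Call a triple $u\in U_p^3$:

- *admissible* if $\sum_k\epsilon_ku_k=0$ for some $\epsilon\in\{0,1,p\}^3$ with at least two entries equal to $1$ (we call $\epsilon$ a *witness*);
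- *flat* if $u_1+u_2+u_3\equiv0\pmod p$;
- a *step* if $u_1+u_2+pu_3=0$ and $u_3\not\equiv\pm u_1\pmod p$.

If a witness has $\epsilon_k\ne1$, then the two entries of $u$ other than $u_k$ sum to $0$ modulo $p$. This gives two facts about an admissible triple and any witness for it.

**(F1)** The triple is flat if and only if $\epsilon=(1,1,1)$.

**(F2)** If $u_1+u_2\equiv0$ and $u_3\not\equiv\pm u_1\pmod p$, then $\epsilon=(1,1,0)$ or $\epsilon=(1,1,p)$.

**Lemma 5.** *Let $r_1,r_2,r_3\in\mathbb Z_p$ be nonzero with sum zero. Then $u=([r_k]_p)_k$ is admissible. It is flat if and only if the three valuations are equal. If it is a step, then $\nu_p(r_3)=\nu_p(r_1)+1$.*

*Proof.* The least valuation $i$ is attained at least twice. Dividing the sum by $p^i$ gives the witness $\epsilon_k=p^{\nu_p(r_k)-i}\bmod p^2$. The statement about flatness follows from (F1). For a step, (F2) applies, and $u_1+u_2=-pu_3\ne0$ excludes $\epsilon_3=0$. ∎

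**Lemma 6.** *Let $g_1,g_2,g_3:\mathbb Z\to U_p$. Suppose that $(g_k(x_k))_k$ is admissible for all $x\in H$, and that $g_k(n)\equiv n\pmod p$ whenever $p\nmid n$. Then there are $s\in H\cap p\mathbb Z^3$ and $\lambda\in U_p$ with $\lambda\equiv1\pmod p$ such that, whenever $p\nmid n$,*
$$g_k(s_k+n)=\lambda n\quad\text{in }U_p,\qquad\qquad g_k(s_k+pn)\equiv n\pmod p.$$

*Proof.* Call an integer a *unit* if $p$ does not divide it. If all coordinates of $x\in H$ are units, the triple $(g_k(x_k))_k$ is flat. By (F1),
$$g_1(x_1)+g_2(x_2)+g_3(x_3)=0.\tag{3}$$

Fix $h\in\mathbb Z$ and $k\ne k'$. Suppose that $n$, $n+h$, $m$, $m+h$ and $n+m+h$ are units. Apply (3) to the two points of $H$ whose coordinates in positions $k,k'$ are $(n+h,m)$ and $(n,m+h)$. Subtracting gives
$$g_k(n+h)-g_k(n)=g_{k'}(m+h)-g_{k'}(m).$$
For any two choices $n,n'$, a single $m$ serves both, since it need only avoid the four residues $0,-h,-n-h,-n'-h$ modulo $p$. Hence, whenever $n$ and $n+h$ are units, $g_k(n+h)-g_k(n)$ has a value $\delta(h)$ independent of $n$ and $k$.

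Choosing $n$ so that $n$, $n+h$ and $n+h+h'$ are units shows that $\delta(h+h')=\delta(h)+\delta(h')$. So $\delta(h)=\lambda h$ for some $\lambda\in\mathbb Z/p^2\mathbb Z$, and there are constants $b_k$ with $g_k(n)=\lambda n+b_k$ on units.

Taking $n=1,2$ gives $\lambda\equiv1$ and $b_k\equiv0\pmod p$. Equation (3) at $(1,1,-2)$ gives $\sum_kb_k=0$. We can therefore choose $s\in H\cap p\mathbb Z^3$ with $\lambda s_k+b_k=0$ for all $k$. This proves the first identity.

For the second we may take $k=3$, since admissibility is symmetric. Let $n$ be a unit and put $u_3=g_3(s_3+pn)$. Choose a unit $m\not\equiv\pm u_3\pmod p$. At the point $s+(m,-m-pn,pn)\in H$ the triple is
$$(\lambda m,\ -\lambda(m+pn),\ u_3).$$
Its first two entries sum to $-pn$, which is nonzero modulo $p^2$. By (F2), the witness is $(1,1,p)$. Thus $pu_3=pn$ modulo $p^2$, that is, $u_3\equiv n\pmod p$. ∎

**Lemma 7.** *Let $f_1,f_2,f_3:\mathbb Z\to U_p$ and $t\in H$. Suppose that $(f_k(x_k))_k$ is admissible for all $x\in H$, and that $f_k(t_k+n)\equiv n\pmod p$ whenever $p\nmid n$. Then there are $\theta\in\mathbb Z_p^3$ with $\sum_k\theta_k=0$ and $\theta\equiv t\pmod p$, and elements $\lambda_0,\lambda_1,\ldots\in U_p$ congruent to $1$ modulo $p$, such that*
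$$f_k(n)=\lambda_i\,[n-\theta_k]_p\qquad\text{whenever }\nu_p(n-\theta_k)=i<\infty.\tag{4}$$

*Proof.* Put $t^{(0)}=t$. Suppose that $t^{(i)}\in H$ and that the sequences $g_k(n)=f_k(t^{(i)}_k+p^in)$ satisfy the hypotheses of Lemma 6. Let $s$ and $\lambda_i$ be given by that lemma, and put $t^{(i+1)}=t^{(i)}+p^is$. The second conclusion of Lemma 6 lets the induction continue. The first gives
$$f_k(t_k^{(i+1)}+p^in')=\lambda_in'\qquad(p\nmid n').$$
Since $t^{(i+1)}\equiv t^{(i)}\pmod{p^{i+1}}$, the points $t^{(i)}$ converge to some $\theta\in\mathbb Z_p^3$. It has sum zero and satisfies $\theta\equiv t^{(i)}\pmod{p^{i+1}}$ for all $i$. If $\nu_p(n-\theta_k)=i$, then $n=t_k^{(i+1)}+p^in'$ with $n'\equiv[n-\theta_k]_p\pmod{p^2}$. This proves (4). ∎

**Lemma 8.** *Let $f:\mathbb Z\to U_p$ and $\theta\in\mathbb Z_p$ satisfy $f(n)\equiv[n-\theta]_p\pmod p$ for all $n\ne\theta$. Then $f$ is not periodic. Moreover, for $n\ne\theta$ and $N\ge1$,*
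$$\nu_p(n-\theta)<N\iff f(n)\equiv f(n+p^N)\equiv f(n+2p^N)\pmod p.$$

*Proof.* Let $h=p^ih'$ with $p\nmid h'$. Choose $d\not\equiv0,-h'\pmod p$, and choose $n$ with $n-\theta\equiv p^id\pmod{p^{i+1}}$. Then $f(n)\equiv d$ and $f(n+h)\equiv d+h'\pmod p$. So $h$ is not a period.

If $\nu_p(n-\theta)<N$, adding a multiple of $p^N$ does not change $[n-\theta]_p$ modulo $p$. Otherwise put $r=(n-\theta)/p^N\in\mathbb Z_p$. At least two of $r,r+1,r+2$ are $p$-adic units, and they are distinct modulo $p$. The corresponding values of $f$ differ modulo $p$. ∎

### 3.2 A fixed Turing machine

Fix a deterministic Turing machine with tape cells indexed by $\mathbb N$ that never moves off the left end. On input $N\ge1$ its initial row is as follows:

- cell $0$ holds $\mathsf{start}$, an end marker carrying the head in its initial state;
- cells $1,\dots,N-1$ hold $\mathsf{one}$;
- all other cells hold $\mathsf{blank}$.

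Choose the machine so that the set of $N$ on which it never halts is $\Pi^0_1$-complete.

Let $\Gamma$ be the finite set of cell contents, each a tape symbol with or without a state. Write $\#$ for the missing cell $-1$. There is a function $F:(\Gamma\cup\{\#\})\times\Gamma\times\Gamma\to\Gamma$ that gives the next content of a cell from the contents of that cell and its two neighbours.

Let $\Theta$ be the set of such triples whose middle entry does not carry the halting state. A pair $(w,w')\in\Theta^2$ is *horizontally compatible* if the last two entries of $w$ are the first two of $w'$. It is *vertically compatible* if the middle entry of $w'$ is $F(w)$.

An *$N$-tiling* is a map $\tau:\mathbb N^2\to\Theta$ such that:

- each pair $(\tau(i,j),\tau(i+1,j))$ is horizontally compatible;
- each pair $(\tau(i,j),\tau(i,j+1))$ is vertically compatible;
- each $\tau(0,j)$ has left entry $\#$;
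- the middle entries of $\tau(\cdot,0)$ form the initial row for input $N$.

By induction on $j$, the middle entries of $\tau(\cdot,j)$ describe the machine at time $j$. Conversely, an infinite run gives such a map. So an $N$-tiling exists if and only if the machine never halts on $N$.

### 3.3 Proof of Proposition 4

Let $A=\mathbb Z/35\mathbb Z\times U_5\times U_7\times\Theta$, and write $a_k=(\rho_k,f^5_k,f^7_k,w_k)$. For $x\in H$ put $f^p(x)=(f_k^p(x_k))_k$. The system $S_N$ imposes the following rules at every $x\in H$, for all $k$ and for $p\in\{5,7\}$.

**(R1)** We have $\rho_k(x_k+1)=\rho_k(x_k)+1$ and $\sum_k\rho_k(x_k)=0$. If $p\nmid\rho_k(x_k)$, then $f^p_k(x_k)\equiv\rho_k(x_k)\pmod p$.

**(R2)** The triple $f^p(x)$ is admissible.

**(R3)** The tiles satisfy three conditions.

- If $f^5(x)$ and $f^7(x)$ are both flat, then $w_1(x_1)=w_2(x_2)=w_3(x_3)$.
- If $f^5(x)$ is a step and $f^7(x)$ is flat, then $(w_1(x_1),w_3(x_3))$ is horizontally compatible.
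- If $f^5(x)$ is flat and $f^7(x)$ is a step, then $(w_1(x_1),w_3(x_3))$ is vertically compatible.

**(R4)** Put $n=x_1$. If $5\nmid\rho_1(n)$, the left entry of $w_1(n)$ is $\#$. If $7\nmid\rho_1(n)$, the middle entry of $w_1(n)$ is given by the first applicable case:

- $\mathsf{start}$, if $5\nmid\rho_1(n)$;
- $\mathsf{one}$, if $f_1^5(n)\equiv f_1^5(n+5^N)\equiv f_1^5(n+2\cdot5^N)\pmod5$;
- $\mathsf{blank}$, otherwise.

These rules use only the offsets in $T_N$, and $R_N$ is computable from $N$.

**An $N$-tiling gives a solution.** Let $\tau$ be an $N$-tiling and let $\theta=(\frac13,\frac13,-\frac23)$. Its coordinates lie in both $\mathbb Z_5$ and $\mathbb Z_7$, and none is an integer. Put
$$\rho_k(n)=n-\theta_k\bmod35,\qquad f_k^p(n)=[n-\theta_k]_p,\qquad w_k(n)=\tau\big(\nu_5(n-\theta_k),\nu_7(n-\theta_k)\big).$$
Rule (R1) is immediate. Rules (R2) and (R3) follow from Lemma 5, and (R4) follows from Lemma 8.

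**Solutions are not periodic.** Take any solution. By (R1) there is $t\in H$ with $\rho_k(n)=n-t_k\bmod35$. By (R1) and (R2), Lemma 7 applies for $p=5$ and $p=7$. Call the resulting points $\theta^5$ and $\theta^7$. By Lemma 8, no $a_k$ is periodic. This proves part 1.

**A solution gives an $N$-tiling.** Say that $n$ has *level* $(i,j)\in\mathbb N^2$ in sequence $k$ if $\nu_5(n-\theta_k^5)=i$ and $\nu_7(n-\theta_k^7)=j$. Its *digits* are then the residues $[n-\theta_k^p]_p\bmod p$ for $p=5,7$. By (4) they equal $f_k^p(n)\bmod p$. By the Chinese remainder theorem, every level occurs in every sequence with every pair of nonzero digits.

Suppose that $n$ in sequence $1$ and $m$ in sequence $k\in\{2,3\}$ have the same level. Suppose also that their digits have nonzero sum at both primes. Then the remaining coordinate of the point $x\in H$ that they determine has that level too, and $f^5(x)$ and $f^7(x)$ are flat. By (R3), $w_1(n)=w_k(m)$.

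Any two integers of the same level in sequence $1$ have a common such partner in sequence $2$. So $w_1$ has a constant value $\tau(i,j)$ on level $(i,j)$. Every integer of level $(i,j)$ in sequence $3$ has such a partner in sequence $1$. So $w_3$ also equals $\tau(i,j)$ on that level.

To check horizontal compatibility, choose $x\in H$ with
$$x-\theta^5\equiv5^i(1,-11,10)\pmod{5^{i+3}},\qquad x-\theta^7\equiv7^j(1,1,-2)\pmod{7^{j+1}}.$$
This is possible because all the prescribed triples have sum zero. Then $x_1$ has level $(i,j)$, $x_3$ has level $(i+1,j)$, and $f^7(x)$ is flat. By (4),
$$f^5(x)=(\lambda_i,\,-11\lambda_i,\,2\lambda_{i+1}).$$
This is a step, since $10(\lambda_{i+1}-\lambda_i)\equiv0\pmod{25}$ and $2\not\equiv\pm1\pmod5$. By (R3), the pair $(\tau(i,j),\tau(i+1,j))$ is horizontally compatible. Vertical compatibility follows by exchanging the primes and using $(1,-15,14)$ in place of $(1,-11,10)$.

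Finally, $\theta^p\equiv t\pmod p$, so $p\nmid\rho_1(n)$ exactly when $\nu_p(n-\theta_1^p)=0$. Rule (R4) and Lemma 8 now give the two boundary conditions. Thus $\tau$ is an $N$-tiling, and part 2 follows. ∎

## 4. Stretching the three layers

Fix $N$ and write $S_N=(A,T,R)$. Define linear forms on $\mathbb Z^2$ by
$$\psi_1(z)=z_1,\qquad\psi_2(z)=z_2,\qquad\psi_3(z)=-z_1-z_2.$$
Together they map $\mathbb Z^2$ bijectively onto $H$. Their kernels are generated by $h_1=(0,1)$, $h_2=(1,0)$ and $h_3=(1,-1)$ respectively.

Put $T'=T+\{0,1,2\}$ and $q=1+\max T'$. Define
$$d_1=d_2=(1,1),\qquad d_3=(-1-q,\,q),\qquad V=\{td_k:t\in T',\ 1\le k\le3\}.$$
Then $\psi_k(d_k)=1$, $0\in V$ and $|V|\le24$. The points of $V$ have distinct, nonnegative second coordinates.

Let $\ell\ge1$ be an integer, and put $L=3\ell$ and $B=A\times\{0,1,2\}$. A *layering* is a triple $\xi$ of maps $\xi_k=(\alpha_k,\varphi_k):\mathbb Z^2\to B$. It is *valid at $z$* if the following hold.

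**(Q1)** $\xi_k(z+h_k)=\xi_k(z)$ for each $k$.

**(Q2)** $\varphi_k(z+Ld_k)=\varphi_k(z)$ for each $k$.

**(Q3)** $\big(\alpha_k(z+L(t+e_k)d_k)\big)_{k,\,t\in T}\in R$, where
$$e_1=e_2=0,\qquad e_3=\Big\lceil\frac{\varphi_1(z)+\varphi_2(z)+\varphi_3(z)}3\Big\rceil\in\{0,1,2\}.$$

Validity at $z$ depends only on the sites $z+h_k$ and $z+LV$. Their number is bounded independently of $\ell$ and $N$. A layering is *valid* if it is valid at every site.

A layering is *slow* if there are maps $\beta_k:\mathbb Z\to B$ and integers $s_k\in[0,\ell)$ with
$$\xi_k(z)=\beta_k\Big(\Big\lfloor\frac{\psi_k(z)+s_k}{\ell}\Big\rfloor\Big).$$
Translates of slow layerings are slow.

**Lemma 9.** *If $S_N$ has a solution, then there is a slow valid layering. If $\xi$ is any valid layering, then $S_N$ has a solution and the triple $\xi$ has no nonzero period.*

*Proof.* Given a solution $(a_k)$, put
$$\alpha_k(z)=a_k(\lfloor\psi_k(z)/L\rfloor),\qquad\varphi_k(z)=\lfloor\psi_k(z)/\ell\rfloor\bmod3.$$
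This layering is slow and satisfies (Q1) and (Q2). Write $\psi_k(z)=Ly_k+\ell\varphi_k(z)+r_k$ with $0\le r_k<\ell$. Summing over $k$ gives
$$-\sum_ky_k=\frac13\sum_k\varphi_k(z)+\frac1L\sum_kr_k.$$
The left side is an integer, and the last term is nonnegative and less than $1$. So the left side equals $e_3$. Hence $(y_k+e_k)_k\in H$, and (Q3) is the rule of $S_N$ at that point.

Conversely, let $\xi$ be valid. By (Q1), $\xi_k(z)$ depends only on $\psi_k(z)$. By (Q2), each $\varphi_k$ is then constant on $L\mathbb Z^2$, and so is $e_3$. Using this constant value, put
$$a_k(n)=\alpha_k(L(n+e_k)d_k).$$
Condition (Q3) at $Ly$ says that $(a_k(\psi_k(y)+t))_{k,t}\in R$. So $(a_k)$ is a solution.

If $\xi$ had a period $v\ne0$, it would also have period $Lv$. Each $a_k$ would then be invariant under the shift by $\psi_k(v)$. Some $\psi_k(v)$ is nonzero, which contradicts Proposition 4. ∎

## 5. A binary SFT with few patterns

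### 5.1 The encoding

Fix an injection $B\to\{0,1\}^b$ and put $J=3b$. This is an absolute constant. The value $\xi(z)\in B^3$ is now a string of $J$ bits, and each bit depends on only one layer $\xi_k$.

Let $M\ge J+1\ge4$. Define a binary configuration $E(\xi)$ by filling each block $Mz+[0,M)^2$ as follows:

- the cells $Mz$ and $Mz+(1,0)$ hold $1$;
- the *data cells* $Mz+(0,j)$, for $1\le j\le J$, hold the bits of $\xi(z)$;
- all other cells hold $0$.

A *mark* of a binary configuration $c$ is a cell $v$ with $c(v)=c(v+(1,0))=1$. The marks of $E(\xi)$ are exactly the points of $M\mathbb Z^2$.

Put
$$W=[-2M,2M]^2\ \cup\ \big(MLV+(\{0\}\times[1,J])\big).$$
This set contains the data cells of all the sites that determine validity at $0$.

For a shape $D\supseteq W$, let $\mathcal P_D$ be the set of all patterns
$$d\mapsto E(\xi)(d+o)\qquad(d\in D),\tag{5}$$
where the offset $o$ lies in $[0,M)^2$ and $\xi$ is a slow layering that is valid at $0$. Only finitely many values of the maps $\beta_k$ affect the pattern or validity at $0$. So $\mathcal P_D$ is computable from $N,\ell,M$ and $D$.

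**Lemma 10.** *The SFT $X(D,\mathcal P_D)$ is nonempty if and only if $S_N$ has a solution. Each of its configurations is non-periodic and is a sum of three periodic binary configurations.*

*Proof.* If $S_N$ has a solution, take a slow valid layering $\xi$. The pattern of $E(\xi)$ at position $Mz+o$ is the pattern (5) for the layering $\xi(z+\cdot)$. Hence $E(\xi)\in X(D,\mathcal P_D)$.

Conversely, let $c\in X(D,\mathcal P_D)$. Since $D\supseteq[-2M,2M]^2$, the marks of $c$ in any square $v+[0,M]^2$ are exactly the points of that square in one coset of $M\mathbb Z^2$. The squares at adjacent positions $v$ share a full set of residues modulo $M\mathbb Z^2$, so they give the same coset. The marks of $c$ therefore form a single coset. After translating $c$, we may assume it is $M\mathbb Z^2$.

The pattern of $c$ at $Mz$ has a mark at its origin. So it has the form (5) with $o=0$. In particular, every block $Mz+[0,M)^2$ encodes an element of $B^3$, and $c=E(\xi)$ for a layering $\xi$.

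Since $D\supseteq W$, each translate $\xi(z+\cdot)$ agrees with a layering valid at $0$ on all sites that determine validity at $0$. Thus $\xi$ is valid. By Lemma 9, $S_N$ has a solution.

If $c$ had a period $v\ne0$, it would have period $Mv$, and $\xi$ would have period $v$. Lemma 9 excludes this.

Finally, let $c_k$ agree with $c$ on the data cells of layer $k$ and vanish elsewhere. By (Q1), $c_k$ has period $Mh_k$. Add the $M\mathbb Z^2$-periodic pairs of ones to $c_1$. Then $c=c_1+c_2+c_3$. ∎

### 5.2 Counting patterns

For an integer $K\ge1$, consider the union of long rows
$$G_K=\{(x,My):x,y\in\mathbb Z,\ |x|\le K\ell M,\ |y|\le K\ell\}.$$

**Lemma 11.** *Let $D=G_K\cup D'$, where $D'\supseteq W$ and each coset of $M\mathbb Z^2$ contains at most $\kappa$ cells of $D'$. Then*
$$|D|\ge M\ell^2,\qquad|\mathcal P_D|\le2^{J\kappa}\big(M^2+2^{4K+1}JM\ell\big).$$

*Proof.* The first bound already holds for $G_K$.

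For the second, fix an offset $o=(o_1,o_2)$. It determines the pattern (5) outside the data cells. The data cells form $J$ cosets of $M\mathbb Z^2$, so $D'+o$ contains at most $J\kappa$ of them. There are therefore at most $2^{J\kappa}$ possible restrictions to $D'$.

If $o_2\notin[1,J]$, then $G_K+o$ contains no data cell, and the restriction to $G_K$ is determined. This case covers at most $M^2$ offsets.

For each of the other $JM$ offsets, all data cells in $G_K+o$ carry the same bit position of the same layer $\xi_k$. They belong to sites $z\in[-K\ell,K\ell]^2$, where
$$\lfloor(\psi_k(z)+s_k)/\ell\rfloor\in[-2K,2K].$$
The restriction to $G_K$ is thus determined by $s_k\in[0,\ell)$ and by one bit from each of $4K+1$ values of $\beta_k$. This leaves at most $2^{4K+1}\ell$ possibilities. Summing over the offsets gives the bound. ∎

### 5.3 Proof of Theorem 1

**Class (a).** Take $M=J+1$, $K=1$ and $D'=W$. A coset of $M\mathbb Z^2$ meets $[-2M,2M]^2$ in at most $25$ cells, and meets the rest of $W$ in at most $|V|\le24$ cells. Lemma 11 with $\kappa=49$ gives
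$$|D|\ge\ell^2,\qquad|\mathcal P_D|\le C\ell,\qquad\text{where } C=2^{49J}(M^2+32JM).$$
The constant $C$ depends on neither $N$ nor $\ell$. For every $\ell\ge C$, the pair $(D,\mathcal P_D)$ is in class (a).

**Class (b).** Take $M=\ell\ge J+1$, and choose $K\ge2$ so that all coordinates of the points of $3V$ are less than $K$ in absolute value. The number $K$ depends only on $N$.

We join consecutive rows of $G_K$. The square $[-2M,2M]^2$ already joins the rows at heights $My$ and $M(y+1)$ for $y\in\{-2,-1,0,1\}$. For every other $y\in[-K\ell,K\ell)$, add the vertical *bridge*
$$\{x_y\}\times[My+1,\,My+M-1],\qquad x_y=\begin{cases}Mz_1&\text{if }(z_1,y)\in LV\text{ for some }z_1,\\ y&\text{otherwise.}\end{cases}$$
This is well defined because the points of $V$ have distinct second coordinates. In both cases $|x_y|\le K\ell M$, so the bridge touches both rows.

Let $D'$ be the union of the square and the bridges, and let $D=G_K\cup D'$. Every nonzero point $(z_1,y)\in LV$ has $3\le y<K\ell$, so its data cells lie on a bridge. Hence $D'\supseteq W$.

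Each row of $D$ is a row of $G_K$, a row of the square, or a single cell of a bridge. Consecutive rows share a column. So $D$ is a row-convex polyomino.

Now fix a coset of $M\mathbb Z^2$. It meets the square in at most $25$ cells and each bridge in at most one. There are at most $24$ bridges of the first kind. As $y$ runs through $[-K\ell,K\ell)$, it takes each residue modulo $M=\ell$ exactly $2K$ times. So the coset meets at most $2K$ bridges of the second kind. Lemma 11 with $\kappa=49+2K$ gives
$$|D|\ge\ell^3,\qquad|\mathcal P_D|\le C_N\ell^2,\qquad\text{where } C_N=2^{J(49+2K)}(1+2^{4K+1}J).$$
The number $C_N$ is computable from $N$ and independent of $\ell$. Whenever $\ell^{3\varepsilon}\ge C_N$, we have $|\mathcal P_D|\le\ell^{2+3\varepsilon}\le|D|^{2/3+\varepsilon}$, and the pair is in class (b).

**Conclusion.** For either class, we can compute from $N$ a pair $(D,\mathcal P_D)$ in the class. By Lemma 10, its SFT is nonempty exactly when $S_N$ has a solution. By Proposition 4, the domino problem on the class is $\Pi^0_1$-hard. It lies in $\Pi^0_1$ by compactness.

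Fix an $N$ for which $S_N$ has a solution, and let $\ell\to\infty$. Lemma 10 gives aperiodic SFTs in the class with $|D|$ arbitrarily large. The same lemma gives the decomposition into three periodic summands. ∎

## 6. Remaining questions

Theorems 1 and 2 determine the order of the threshold for arbitrary shapes, but our constant $C$ is very large and we do not know the best one. For polyominoes, they place the critical exponent between $1/2$ and $2/3$, and we do not determine it. Our shapes are not convex, so the examples have no bearing on Nivat's conjecture itself.
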